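\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hil}{\mathcal{H}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Real}{Re}

\begin{document}

\title[On the virial theorem for negative ions]%
{On the virial theorem for negative ions, and the absence of embedded eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Ionization conjecture, virial theorem, embedded eigenvalues, screening}
\subjclass[2020]{Primary: 81V45; Secondary: 35J10, 81Q10}

\begin{abstract}
A virial theorem and bounds on the screened potential are used to locate the eigenvalues, embedded or not, of the Schr\"odinger operator for $N$ electrons and a nucleus of charge $Z$. It is shown that an eigenvalue at height $\tau$ above the lowest energy attainable with any number of electrons can occur only if $N\le Z+C(1+\tau)^{3/7}$, with a universal constant $C$. Thus the strong ionization conjecture of Lenzmann and Lewin holds in every bounded range of excitation energies, uniformly in $Z$. It is also shown that there is no eigenvalue at any energy if $N\ge 2Z+2\sqrt Z+1$. The previous bound was $4Z+1$.
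\end{abstract}

\maketitle

\section{Introduction}

The non-relativistic Hamiltonian of $N$ electrons in the field of a fixed nucleus is, in suitable units,
\begin{equation}\label{ham}
H_N:=\sum_{j=1}^N\Bigl(-\Delta_j-\frac{Z}{|x_j|}\Bigr)+\sum_{j<k}\frac1{|x_j-x_k|}.
\end{equation}
We use the following conventions.
\begin{itemize}
\item The nuclear charge $Z\ge1$ is real. The operator $H_N$ acts in the antisymmetric space $\Hil_N=\bigwedge^N L^2(\R^3;\mathbb C^2)$. Its domain and form domain consist of the functions of Sobolev class $H^2$ and $H^1$ respectively. We set $H_0=0$ on $\Hil_0=\mathbb C$.
\item $E_N=\inf\sigma(H_N)$, $E_*=\inf_{N\ge0}E_N$, and $h=H_N-E_*\ge0$.
\item $A[\psi]$ is the value at $\psi$ of the quadratic form of $A$. An inequality between operators in which $N$ is not specified is meant in the form sense, for every $N\ge0$.
\item $n(S)$ is multiplication by the number of indices $j$ with $x_j\in S$, and $B(x,R)$ is the open ball with centre $x$ and radius $R$.
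\item $C$ and $c$ are positive universal constants, which may change from line to line.
\end{itemize}

By the HVZ theorem, the essential spectrum of $H_N$ is $[E_{N-1},\infty)$, and by a theorem of Balslev and Combes there is no singular continuous spectrum (see \cite{RS}). Lieb \cite{L} proved that $E_N=E_{N-1}$ if $N\ge2Z+1$. Hence $E_*=E_N$ for some $N<2Z+1$. On dropping the repulsion and filling hydrogenic levels we obtain
\begin{equation}\label{Estar}
-CZ^{7/3}\le E_*\le0 .
\end{equation}

The ionization conjecture asserts that $H_N$ has no ground state if $N>Z+C$. Asymptotic neutrality was proved in \cite{LSST}, the bound $Z+CZ^{5/7}$ is due to \cite{FS,SSS}, and an explicit improvement of Lieb's bound was given in \cite{N1}. Solovej \cite{S} proved the conjecture in Hartree--Fock theory. It has recently been proved for the full Hamiltonian, and for molecules too, in the preprint \cite{O}. These results concern the bottom of the spectrum, and they leave open whether a highly negative ion can have bound states embedded in the continuum.

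The stronger conjecture that $H_N$ has no eigenvalue at all if $N>Z+C$ goes back to Lenzmann and Lewin \cite{LL}; see also the survey \cite{N2}. It is proved in \cite{LL} that there is no eigenvalue if $N\ge4Z+1$. To our knowledge this has remained the best bound that covers embedded eigenvalues, even those just above the bottom of the spectrum.

We shall prove that every eigenvalue $E$ of $H_N$ satisfies
\begin{equation}\label{main}
N\le Z+C\,(1+E-E_*)^{3/7}.
\end{equation}
This settles the conjecture of Lenzmann and Lewin in every bounded range of excitation energies $E-E_*$. It also gives $N\le Z+o(Z)$ for all bound states with $E-E_*=o(Z^{7/3})$. In spectral terms, if $N>Z+C$ the spectrum of $H_N$ is $[E_*,\infty)$, and an initial interval of length $c(N-Z)^{7/3}$ contains no eigenvalue. We also prove that there is no eigenvalue at any energy if
\begin{equation}\label{main2}
N\ge2Z+2\sqrt Z+1 .
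\end{equation}
This improves on $4Z+1$ for every $Z>1$ and agrees to leading order with Lieb's bound for ground states. We do not prove the conjecture without a restriction on the energy. The obstacle is described at the end of the paper.

The plan of the proof is the one used by Balinsky and Evans \cite{BE} for the Brown--Ravenhall operator. A virial theorem gives a first identity for the eigenvector, and the eigenvalue equation tested against a multiplier gives a second. The second identity removes the term in the first that cannot be estimated directly. Here that term is the excitation energy of the ion left behind when one outer electron is taken away.

Several other ideas are borrowed. The vector field $|x|x$ and the elementary bound $K\ge\frac12$ below are from \cite{LL}. Multipliers depending on one electron were used by Benguria and by Lieb \cite{L}. The division into inner and outer electrons, with universal bounds on the screened potential, follows \cite{SSS,S}. The comparison functions in Section~3 are modelled on the maximum principle of Thomas--Fermi theory \cite{LS}; we apply that principle to the lowest energy of the atom in the presence of a movable test charge. For ground states, \eqref{main} recovers the atomic case of \cite{O}, and we claim nothing new for that case. We do not use \cite{O}, but the estimates of Section~3 may overlap with estimates made there.

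\section{The Virial Theorem}

Write $r_j=|x_j|$, and let $\nabla_j^\perp$ be the part of $\nabla_j$ orthogonal to $x_j$. For a function $a$ on $[0,\infty)$ put
\[
X(x)=a(|x|)\frac{x}{|x|},\qquad
K_a(x,y)=\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^3}.
\]

\begin{theorem}\label{virial}
Let $a\in C^3[0,\infty)$ be real and bounded together with its first three derivatives, and let $a(0)=a'(0)=0$. If $\Psi$ is an eigenvector of $H_N$, then
\begin{multline}\label{vir}
2\sum_j\int\Bigl\{a'(r_j)\Bigl|\partial_{r_j}\Psi+\frac{\Psi}{r_j}\Bigr|^2
+\frac{a(r_j)}{r_j}|\nabla_j^\perp\Psi|^2\Bigr\}
+\sum_{j<k}K_a(x_j,x_k)[\Psi]\\
=\sum_j\Bigl\{\frac{Za(r_j)}{r_j^2}+\frac12a'''(r_j)\Bigr\}[\Psi].
\end{multline}
\end{theorem}

\begin{corollary}\label{vircor}
If in addition $a$ is non-decreasing, then $K_a\ge0$ and
\begin{equation}\label{virineq}
\sum_{j<k}K_a(x_j,x_k)[\Psi]\le
\sum_j\Bigl\{\frac{Za(r_j)}{r_j^2}+\frac12a'''(r_j)\Bigr\}[\Psi].
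\end{equation}
\end{corollary}

The second identity involves the total electrostatic potential, which for each $y\ne0$ is the multiplication operator
\[
\Phi(y)=\frac Z{|y|}-\sum_j\frac1{|y-x_j|}.
\]
For a normalized $\Psi\in\Hil_N$ with $N\ge1$, let $\Psi_y=\sqrt N\,\Psi(y,\cdot)$. This is a pair of vectors in $\Hil_{N-1}$, one for each spin of the electron at $y$, and forms evaluated at $\Psi_y$ are summed over the pair. The particle and kinetic energy densities are
\[
\rho(y)=\|\Psi_y\|^2,\qquad T(y)=\|\nabla_y\Psi_y\|^2 .
\]

\begin{lemma}\label{mult}
Let $W(y)$ be the sum of a bounded real function and $\delta(1+|y|^2)$, where $\delta\ge0$. Let $b\in\R$, and define $h'=h+\sum_jW(x_j)+b$ for every particle number. Suppose that $\Psi\in\Hil_N$ is normalized, $N\ge1$, and $h'\Psi=\tau\Psi$. If $w\in C^2(\R^3)$ is real and bounded together with its first two derivatives, then
\begin{equation}\label{multid}
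\int\Bigl(wT-\frac12\rho\,\Delta w\Bigr)\dd y
+\int w(y)\bigl\{h'+W(y)-\Phi(y)\bigr\}[\Psi_y]\dd y=\tau\int w\rho\dd y .
\end{equation}
\end{lemma}

\begin{proof}
On $N$ particles, $h'$ is the sum of $-\Delta_1+W(x_1)-\Phi(x_1)$ and the operator $h'$ for $x_2,\dots,x_N$, where $\Phi$ refers to these $N-1$ particles. The eigenvalue equation also holds against test functions that are not antisymmetric, because $h'$ commutes with permutations. Test it with $Nw(x_1)\Psi$, take the real part, and integrate the term $\frac12\nabla w\cdot\nabla_1|\Psi|^2$ by parts.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{virial}]
The field $X$ is bounded together with its first two derivatives, and $\Psi\in H^2$. Hence
\[
\mathcal A\Psi:=\sum_j\Bigl(X(x_j)\cdot\nabla_j+\frac12(\Div X)(x_j)\Bigr)\Psi
\]
belongs to $H^1$, and $\Real(\Psi,\mathcal A\Psi)=0$. Let $V$ be the potential in \eqref{ham}. Testing the eigenvalue equation with $\mathcal A\Psi$ and integrating by parts gives
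\begin{multline}\label{vir1}
\sum_j\int\Bigl\{2\,\nabla_j\overline\Psi\cdot DX(x_j)\nabla_j\Psi
-\frac12(\Delta\Div X)(x_j)|\Psi|^2\Bigr\}\\
=\sum_j\int X(x_j)\cdot\nabla_jV\,|\Psi|^2 .
\end{multline}
The integrations by parts are valid for functions in $C_0^\infty$, and they extend to $H^2$ by Hardy's inequality. Now
\[
\sum_jX(x_j)\cdot\nabla_jV=\sum_j\frac{Za(r_j)}{r_j^2}-\sum_{j<k}K_a(x_j,x_k).
\]
The symmetric matrix $DX$ has the radial eigenvalue $a'$ and the tangential eigenvalue $a/r$, and $\Delta\Div X=a'''+4a''/r$. Finally, for $u\in H^1(\R^3)$,
\[
\int a'|\partial_ru|^2=\int a'\Bigl|\partial_ru+\frac ur\Bigr|^2+\int\frac{a''}r|u|^2 .
\]
Substitution in \eqref{vir1} yields \eqref{vir}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{vircor}]
We have $a\ge0$ and $a'\ge0$, so the first sum in \eqref{vir} is non-negative. Also,
\[
(X(x)-X(y))\cdot(x-y)\ge\bigl(a(|x|)-a(|y|)\bigr)(|x|-|y|)\ge0. \qedhere
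\]
\end{proof}

We shall apply the corollary to the increasing functions
\begin{equation}\label{aR}
a_R(s)=\frac{s^2}{1+s^2/R^2}.
\end{equation}
They satisfy $a_R\le s^2$, $a_R'\le2s$, $|a_R''|\le2$ and $|a_R'''|\le C/R$. As $R\to\infty$, the kernel $K_{a_R}$ tends pointwise to
\begin{equation}\label{K}
K(x,y)=\frac{|x|+|y|}{2|x-y|}\Bigl(1+\frac{(|x|-|y|)^2}{|x-y|^2}\Bigr)\ge\frac12 .
\end{equation}
The next lemma shows that, averaged over many pairs, $\frac12$ can almost be replaced by $1$. It uses a positive definite minorant, a familiar device for point charges on a sphere \cite{Y}.

\begin{lemma}\label{kernel}
If $x_1,\dots,x_N$ are distinct non-zero points and $0<q<1$, then
\[
\sum_{j\ne k}K(x_j,x_k)\ge\sqrt q\,N\Bigl(N-\frac1{1-q}\Bigr).
\]
\end{lemma}

\begin{proof}
For $x,y\ne0$, let $t\le1$ be the ratio of the smaller of $|x|,|y|$ to the larger, and let $u$ be the cosine of the angle between $x$ and $y$. With $P_l$ the Legendre polynomials, put
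\[
G(z)=(1-2uz+z^2)^{-1/2}=\sum_{l\ge0}z^lP_l(u).
\]
Since $K=-(|x|^2\partial_{|x|}+|y|^2\partial_{|y|})|x-y|^{-1}$, we have $K=G(t)+(1-t)\,t\,G'(t)$. Define
\begin{align*}
K^{(q)}(x,y)&=G(qt)+(1-t)\,qt\,G'(qt)\\
&=1+\sum_{l\ge1}q^l\bigl\{(l+1)t^l-l\,t^{l+1}\bigr\}P_l(u).
\end{align*}
Write $t=e^{-|\sigma|}$, where $\sigma=\log|x|-\log|y|$. The expression in braces, as a function of $\sigma$, has the Fourier transform
\[
2l(l+1)\Bigl(\frac1{l^2+\xi^2}-\frac1{(l+1)^2+\xi^2}\Bigr)>0 .
\]
It is therefore a positive definite kernel. So is $P_l(u)$, and so is their product. Hence $\sum_{j,k}K^{(q)}(x_j,x_k)\ge N^2$. Since $K^{(q)}(x,x)=1/(1-q)$, it remains to prove that $K\ge\sqrt q\,K^{(q)}$ for $x\ne y$.

Put $z=qt$ and $P(z)=G+2zG'=(1-z^2)G^3$. Then
\[
q\,\partial_q\bigl(\sqrt q\,K^{(q)}\bigr)=\tfrac12\sqrt q\,\bigl\{P(z)+(1-t)zP'(z)\bigr\}.
\]
From $(z-u)G^2\le1/(1+z)$ we get $P'/P\ge-(3-z)/(1-z^2)$. As $0\le1-t\le1-z$,
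\[
(1-t)z\frac{P'}P\ge-\frac{z(3-z)}{1+z}\ge-1 .
\]
Thus $\sqrt q\,K^{(q)}$ is non-decreasing in $q$. It tends to $K$ as $q\to1$, and the lemma follows.
\end{proof}

\section{Bounds for the screened potential}

Let $v_\ell$ be the potential of a unit charge spread uniformly over $B(0,\ell)$. It is radially decreasing, and
\[
v_\ell(y)=\frac1{|y|}\quad(|y|\ge\ell),\qquad
0<v_\ell(y)\le\min\Bigl(\frac1{|y|},\frac3{2\ell}\Bigr).
\]
For $0<\eps<1$ and $x\ne0$, the mean of $\Phi$ over $B(x,\eps|x|)$ is
\[
\Phi_\eps(x)=\frac Z{|x|}-\sum_jv_{\eps|x|}(x-x_j)\ \ge\ \Phi(x).
\]
The three estimates below are operator inequalities. They can therefore be applied to the states $\Psi_y$ of Lemma~\ref{mult}, as well as to eigenvectors.

\begin{proposition}\label{upper}
For $\lambda\ge1$ and $x\ne0$,
\begin{equation}\label{U}
\Phi_{1/8}(x)\le C\Bigl(\frac1{|x|^4}+\frac\lambda{|x|}\Bigr)+\frac h\lambda .
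\end{equation}
\end{proposition}

\begin{proposition}\label{count}
For $\lambda\ge1$ and $0<R\le|x|/100$,
\begin{equation}\label{M}
n(B(x,R))\le C\Bigl(\lambda+\frac{R^3}{|x|^6}\Bigr)+\frac{Rh}\lambda .
\end{equation}
Consequently, for $\lambda\ge1$ and $r>0$,
\begin{align}
n(\{r\le|y|<2r\})&\le C\Bigl(\lambda+\frac1{r^3}+\frac{rh}\lambda\Bigr),\label{shell}\\
\sum_{j:\,|x_j|\ge r}\frac1{|x_j|}&\le C\Bigl(\frac\lambda r+\frac1{r^4}+\frac h\lambda\Bigr).\label{tail}
\end{align}
\end{proposition}

\begin{proposition}\label{lower}
There is a universal $\eps\in(0,\frac12)$ such that, for $6\le\lambda\le Z$ and $|x|\ge Z^{-1/3}$,
\begin{equation}\label{Lo}
\Phi_\eps(x)\ge\frac{\eps^2}{|x|^4}-\frac{\eps^{-5}\lambda^{7/6}}{|x|^{1/2}}-\frac h\lambda .
\end{equation}
\end{proposition}

The proofs need two lemmas. The first ensures that extremal states exist. For $\delta>0$ let
\[
h_\delta=h+\delta\sum_j(1+|x_j|^2).
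\]
Compactly supported functions are dense in $H^1$. It therefore suffices to prove each proposition with $h_\delta$ in place of $h$, allowing an additive error that tends to zero with $\delta$.

\begin{lemma}\label{exist}
Let $\delta>0$ and let $v\in L^\infty(\R^3)$ be real. The infimum over $N$ of the spectra of $h_\delta+\sum_jv(x_j)$ is an eigenvalue for some $N$, and it depends continuously on $v\in L^\infty$.
\end{lemma}

\begin{proof}
For each $N$ the operator has compact resolvent. By \eqref{Estar}, applied with nuclear charge $2Z$, we have $h\ge-\frac12\sum_j\Delta_j-CZ^{7/3}$. Filling the levels of the harmonic oscillator gives $h_\delta\ge c\sqrt\delta\,N^{4/3}-CZ^{7/3}$. Hence, for $v$ in a bounded set, only finitely many $N$ need be considered. Both assertions follow.
\end{proof}

The second lemma is a local form of the exclusion principle, in the spirit of Dyson and Lenard \cite{DL}. Put
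\[
w_{x,R}(y)=\bigl(1-|y-x|^2/R^2\bigr)_+^6 .
\]
Note that $w_{x,R}\ge1/6$ on $B(x,R/2)$.

\begin{lemma}\label{pauli}
Let $\Psi\in\Hil_N$ be normalized and of class $H^1$. Let $w=w_{x,R}$ and $V\in\R$. If
\[
\int\Bigl(wT-\frac12\rho\,\Delta w\Bigr)\dd y\le V\int w\rho\dd y,
\]
then $\int w\rho\dd y\le C(1+R^3V_+^{3/2})$.
\end{lemma}

\begin{proof}
By translation and scaling we may take $x=0$ and $R=1$. Let $m(s)=\int_{B(0,s)}\rho$. The one-particle density matrix of $\Psi$ lies between $0$ and $1$, and the $k$th Neumann eigenvalue of $B(0,s)$ is at least $c(k-1)^{2/3}s^{-2}$. Allowing for spin, we obtain for $s\le1$
\[
\int_{B(0,s)}T\ge cs^{-2}(m(s)-2)_+^{5/3}\ge c\,m(s)^{5/3}-C .
\]
Let $\mu$ be the probability measure $12s(1-s^2)^5\dd s$ on $(0,1)$. Then $w=\int1_{B(0,s)}\dd\mu(s)$, and
\[
\Delta w\le120(1-|y|^2)_+^4=80\int(1-s^2)^{-2}1_{B(0,s)}\dd\mu(s).
\]
The hypothesis therefore gives
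\[
c\int m^{5/3}\dd\mu\le C+\int\bigl(V_++40(1-s^2)^{-2}\bigr)m\dd\mu .
\]
Since $\int(1-s^2)^{-5}\dd\mu=6$, Young's inequality yields $\int m^{5/3}\dd\mu\le C(1+V_+^{5/2})$. As $\int w\rho=\int m\dd\mu$, the result follows from Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{upper}]
Let $\Lambda(x)=|x|^{-4}+\lambda|x|^{-1}+\delta(1+|x|^2)$. Let $\Gamma$ be the supremum of
\[
\Lambda(x)^{-1}\bigl\{\Phi_{1/8}(x)-h_\delta/\lambda\bigr\}[\psi]
\]
over $x\ne0$, over all particle numbers, and over normalized $\psi$. We have to bound $\Gamma$ by a universal constant, so we suppose that $\Gamma$ is large and derive a contradiction.

The quotient is at most $Z/(|x|\Lambda(x))$, which tends to zero as $x\to0$ and as $x\to\infty$. By Lemma~\ref{exist}, the supremum is attained at some $x_0$ and $\Psi$. Put $r=|x_0|$, $\ell=r/8$ and $M=\Gamma\Lambda(x_0)$. Then
\begin{equation}\label{u1}
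h':=h_\delta-\lambda\Phi_{1/8}(x_0)+\lambda M\ge0,\qquad h'[\Psi]=0 .
\end{equation}
For $|z-x_0|\le4\ell$ we have $\Lambda(z)\le16\Lambda(x_0)$, and so
\begin{equation}\label{u2}
\Phi(z)\le\Phi_{1/8}(z)\le16M+h_\delta/\lambda .
\end{equation}

We first bound the number of electrons near $x_0$. By Newton's theorem, the mean of $\Phi(z)-\Phi_{1/8}(x_0)$ over the sphere $|z-x_0|=4\ell$ is
\[
\sum_j\Bigl\{v_\ell(x_0-x_j)-\frac1{\max(4\ell,|x_0-x_j|)}\Bigr\}
\ge\frac{n(B(x_0,2\ell))}{4\ell}.
\]
Hence \eqref{u1} and \eqref{u2} give
\begin{equation}\label{u3}
n(B(x_0,2\ell))[\Psi]\le60M\ell .
\end{equation}
Let $s=(40/M)^{1/2}$. Since $r^2\Lambda(x_0)\ge r^{-2}+r\ge1$ and $\Gamma$ is large, $s\le\ell/2$. For $z\in B(x_0,\ell)$ let $p(z)=n(B(z,2s))[\Psi]$. By \eqref{u3} and $M\ge\Gamma r^{-4}$, the mean $\bar p$ of $p$ over $B(x_0,\ell)$ satisfies
\[
\bar p\le(2s/\ell)^3\,60M\ell\le C(Mr^4)^{-1/2}\le C\Gamma^{-1/2}\le1/100 .
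\]

Next we make room for one more electron. For $z\in B(x_0,\ell)$ define
\[
\vartheta=\frac\pi2\max_j\min\bigl\{1,(2-|x_j-z|/s)_+\bigr\},\qquad
\Psi_1=\Psi\cos\vartheta,\quad\Psi_2=\Psi\sin\vartheta,
\]
with $\vartheta=0$ if there are no electrons. The function $\vartheta$ is symmetric, $|\nabla\vartheta|\le\pi/(2s)$, and $\vartheta=0$ unless some $x_j$ lies in $B(z,2s)$. Thus
\[
\|\Psi_2\|^2\le p(z),\qquad\bigl\||\nabla\vartheta|\Psi\bigr\|^2\le3p(z)s^{-2}.
\]
The IMS localization formula and the positivity of $h'$ and $h_\delta$ now give
\begin{equation}\label{u4}
h'[\Psi_1]\le3p(z)s^{-2},\qquad h_\delta[\Psi_2]\le h_\delta[\Psi]+3p(z)s^{-2}.
\end{equation}

The function $\Psi_1$ vanishes when some $x_j$ lies in $B(z,s)$. Let $f$ be the normalized Dirichlet ground state of this ball, with either spin, and evaluate $h'\ge0$ at $f\wedge\Psi_1$. There are no exchange terms, because the supports are disjoint. By Newton's theorem, the interaction of the new electron with the nucleus and the other electrons is $-\Phi(z)[\Psi_1]$. Its kinetic energy is $\pi^2s^{-2}\|\Psi_1\|^2$. The remaining potential $\delta(1+|y|^2)+\lambda v_\ell(y-x_0)$ is at most $12\Lambda(x_0)$ on $B(z,s)$. Therefore, by \eqref{u4},
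\[
\Phi(z)[\Psi_1]\le(\pi^2+3p(z))s^{-2}+12\Lambda(x_0).
\]
On the other hand, \eqref{u2} and \eqref{u4} give
\[
\Phi(z)[\Psi_2]\le16Mp(z)+h_\delta[\Psi]/\lambda+3p(z)s^{-2}.
\]
Add these inequalities and average over $z\in B(x_0,\ell)$. The left-hand side becomes $\Phi_{1/8}(x_0)[\Psi]$, which equals $M+h_\delta[\Psi]/\lambda$ by \eqref{u1}. Hence
\[
M\le\frac{\pi^2+6\bar p}{40}M+16\bar pM+12\Lambda(x_0)\le\frac M2+12\Lambda(x_0).
\]
This means that $\Gamma\le24$, which is the required contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{count}]
Let $0<R\le|x|/50$, $w=w_{x,R}$ and $n_w=\sum_jw(x_j)$. We shall show that
\begin{equation}\label{m0}
n_w\le C(\lambda+R^3|x|^{-6})+Rh_\delta/\lambda .
\end{equation}
By Lemma~\ref{exist}, there are $b\in\R$ and a normalized $\Psi$ such that
\[
h':=h_\delta-\lambda n_w/R+b\ge0,\qquad h'\Psi=0 .
\]
If $b\le0$, then \eqref{m0} is immediate, so assume that $b>0$. Put $\nu=n_w[\Psi]=\int w\rho$. Then $b\le\lambda\nu/R$, whence $n_w\le\nu+Rh_\delta/\lambda$. It remains to bound $\nu$.

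If $y$ and $x_j$ lie in $B(x,R)$, then $|y|\ge49R$ and
\[
\frac1{|y-x_j|}-v_{|y|/8}(y-x_j)\ge\frac1{2R}-\frac{12}{|y|}\ge\frac1{4R}.
\]
Thus $\Phi(y)\le\Phi_{1/8}(y)-n_w/(4R)$ for $y\in B(x,R)$. Apply \eqref{U} with $8\lambda$ in place of $\lambda$, and use $h\le h'+\lambda n_w/R$. This gives
\[
\Phi(y)\le C\Bigl(\frac1{|x|^4}+\frac\lambda R\Bigr)+h'-\frac{n_w}{8R},
\qquad y\in B(x,R).
\]
We insert this in \eqref{multid}, where now $\tau=0$ and $W\ge-\lambda/R$. The terms containing $h'$ cancel, and
\[
\int w(y)\,n_w[\Psi_y]\dd y=\sum_{j\ne k}\bigl(w(x_j)w(x_k)\bigr)[\Psi]\ge\nu^2-\nu .
\]
Hence the hypothesis of Lemma~\ref{pauli} holds with
\[
V=\frac{C}{|x|^4}+\frac{C\lambda}R-\frac\nu{8R}.
\]
Either $\nu\le8C\lambda$, or else $V\le C|x|^{-4}$ and the lemma bounds $\nu$ by a constant times $1+R^3|x|^{-6}$. This proves \eqref{m0}.

Since $n(B(x,R/2))\le6n_w$, we obtain \eqref{M} on replacing $R$ by $2R$ and $\lambda$ by $12\lambda$. The shell in \eqref{shell} is covered by a fixed number of balls of radius $r/100$ with centres in the shell, and this gives \eqref{shell}. For \eqref{tail}, apply \eqref{shell} with $2^kr$ and $2^{k/2}\lambda$ in place of $r$ and $\lambda$, divide by $2^kr$, and sum over $k\ge0$.
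\end{proof}

\begin{proof}[Proof of Proposition~\ref{lower}]
Let $0<\eps\le10^{-4}$. Its value will be fixed at the end, and the constants $C,c$ do not depend on it. Put
\[
\varphi(x)=\eps^2|x|^{-4}-\eps^{-5}\lambda^{7/6}|x|^{-1/2}.
\]

We begin near the nucleus. The operator $H_N-Z\sum_j|x_j-x|^{-1}$ is the mean of two atomic Hamiltonians with nuclear charge $2Z$, centred at $0$ and at $x$. By \eqref{Estar}, there is a universal $C_0\ge1$ such that
\[
\sum_j\frac1{|x_j-x|}\le C_0Z^{4/3}+\frac hZ .
\]
Let $r_0=Z^{-1/3}/(4C_0)$. Since $\lambda\le Z$, we have, for small $\eps$,
\begin{equation}\label{l1}
\Phi_\eps(x)+\frac h\lambda\ge\frac Z{2|x|}\ge\frac{Zr_0^3}{2|x|^4}\ge\varphi(x)
\qquad(r_0\le|x|\le2r_0).
\end{equation}

Let $\kappa$ be the infimum of $\{\Phi_\eps(x)+h_\delta/\lambda\}[\psi]-\varphi(x)$ over $|x|\ge r_0$, over all particle numbers, and over normalized $\psi$. We must show that $\kappa\ge0$, so suppose that $\kappa<0$. For large $|x|$ the expression is non-negative for all $N$, because $\Phi_\eps(x)\ge-3N/(2\eps|x|)$, $h_\delta\ge\delta N$ and $\varphi(x)<0$. By \eqref{l1} and Lemma~\ref{exist}, the infimum is attained at some $x_0$ and $\Psi$, with $r:=|x_0|>2r_0$. Thus
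\[
h':=h_\delta+\lambda\bigl(\Phi_\eps(x_0)-\varphi(x_0)-\kappa\bigr)\ge0,\qquad h'\Psi=0 .
\]
Put
\[
\ell=\eps r,\qquad\beta=\eps^2r^{-4},\qquad\gamma=\eps^{-5}\lambda^{7/6}r^{-1/2},
\]
so that $\varphi(x_0)=\beta-\gamma$. For $z\in B(x_0,20\ell)$ we have $|z|\ge r_0$, $\eps|z|\le2\ell$, and
\begin{equation}\label{l2}
|\varphi(z)-\varphi(x_0)|\le\omega:=C\eps(\beta+\gamma),\qquad
\Delta\varphi(z)\ge c(\beta+\gamma)r^{-2}.
\end{equation}
We also note that
\begin{equation}\label{l3}
\frac\lambda\ell=\eps^3\beta^{1/7}\gamma^{6/7}\le\eps^3(\beta+\gamma),\qquad
\ell^2r^{-6}=\beta,\qquad\ell^2\beta^{1/2}=\eps^3 .
\end{equation}
We shall derive incompatible lower and upper bounds for the number of electrons in $B(x_0,3\ell)$.

For the lower bound, minimality gives
\[
\{\Phi_\eps(z)-\Phi_\eps(x_0)\}[\Psi]\ge\varphi(z)-\varphi(x_0).
\]
Average this over the sphere $|z-x_0|=\ell$. By \eqref{l2}, the right-hand side becomes at least $c\eps^2(\beta+\gamma)$. On the left, Newton's theorem shows that neither the nucleus nor the electrons outside $B(x_0,3\ell)$ contribute. Each of the other electrons contributes at most $3/(2\ell)$. Therefore
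\begin{equation}\label{l4}
n(B(x_0,3\ell))[\Psi]\ge c\,\eps^2(\beta+\gamma)\ell .
\end{equation}
In particular, $\Psi$ contains at least one electron.

For the upper bound we need an operator estimate for $\Phi$ near $x_0$. Let $n'=n(B(x_0,20\ell))$, and let $\Phi^{\rm far}$ be the potential of the nucleus and of the electrons outside $B(x_0,20\ell)$. Then
\[
\Phi_\eps(z)\le\Phi^{\rm far}(z)\quad(|z-x_0|\le12\ell),\qquad
\Phi^{\rm far}(x_0)\le\Phi_\eps(x_0)+\frac{3n'}{2\ell}.
\]
Take any normalized $\psi$ in the form domain of $h_\delta$, with any particle number. The function
\[
u(z)=\{\Phi^{\rm far}(z)+h_\delta/\lambda\}[\psi]-\kappa-\varphi(x_0)+\omega
\]
is harmonic in $B(x_0,12\ell)$. It is non-negative there, by the definition of $\kappa$ and \eqref{l2}, and
\[
u(x_0)\le\Bigl\{\frac{h'}\lambda+\frac{3n'}{2\ell}\Bigr\}[\psi]+\omega .
\]
Harnack's inequality gives $u(y)\le6u(x_0)$ for $|y-x_0|\le6\ell$. Since $\Phi\le\Phi^{\rm far}$, $\kappa<0$ and $\lambda\ge6$, it follows that for these $y$
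\[
\Phi(y)\le\beta-\gamma+5\omega+h'+\frac{9n'}\ell-\frac{h_\delta}\lambda .
\]
Apply \eqref{M} with $R=20\ell$ and with $180\lambda$ in place of $\lambda$. By \eqref{l3}, this gives $9n'/\ell\le C\lambda/\ell+C\beta+h/\lambda$.

The one-particle potential in $h'$ is
\[
W(y)=\delta(1+|y|^2)-\lambda v_\ell(y-x_0)\ge-\frac{3\lambda}{2\ell}.
\]
Using \eqref{l3} again, we conclude that, for small $\eps$,
\[
\Phi(y)-W(y)\le C\beta-(1-C\eps)\gamma+h'\le C\beta+h'
\qquad(|y-x_0|\le6\ell).
\]
Insert this in \eqref{multid} with $w=w_{x_0,6\ell}$ and $\tau=0$. The terms containing $h'$ cancel, so Lemma~\ref{pauli} applies with $V=C\beta$. By \eqref{l3} and $\lambda\ge1$,
\[
n(B(x_0,3\ell))[\Psi]\le C(1+\ell^3\beta^{3/2})\le C\eps^3(\beta+\gamma)\ell .
\]
This contradicts \eqref{l4} when $\eps$ is a sufficiently small universal constant.
\end{proof}

\section{The absence of embedded eigenvalues}

We first prove the bound that holds at all energies. Its proof does not use antisymmetry.

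\begin{theorem}\label{thm1}
If $N\ge2Z+2\sqrt Z+1$, then $H_N$ has no eigenvalue.
\end{theorem}

\begin{proof}
Let $\Psi$ be a normalized eigenvector. Corollary~\ref{vircor} with $a=a_R$ gives
\[
\sum_{j<k}K_{a_R}(x_j,x_k)[\Psi]\le ZN+\frac{CN}R .
\]
Let $R\to\infty$. By Fatou's lemma and Lemma~\ref{kernel},
\[
\sqrt q\Bigl(N-\frac1{1-q}\Bigr)\le2Z\qquad(0<q<1).
\]
The choice $1/q=1+Z^{-1/2}$ yields
\[
N\le2Z\sqrt{1+Z^{-1/2}}+\sqrt Z+1<2Z+2\sqrt Z+1. \qedhere
\]
\end{proof}

Our main result is the following.

\begin{theorem}\label{thm2}
There is a universal constant $C$ such that, for all $Z\ge1$ and $N\ge1$, every eigenvalue $E$ of $H_N$ satisfies
\[
N\le Z+C(1+E-E_*)^{3/7}.
\]
\end{theorem}

\begin{corollary}\label{cor}
There are universal constants $C_1,c_1>0$ such that, if $N>Z+C_1$, then $\sigma(H_N)=[E_*,\infty)$ and $H_N$ has no eigenvalue in
\[
\bigl[E_*,\,E_*+c_1(N-Z)^{7/3}\bigr].
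\]
The spectrum in this interval is purely absolutely continuous.
\end{corollary}

The virial theorem involves forces rather than potentials, and so one more estimate is needed.

\begin{lemma}\label{force}
Let $\lambda\ge1$ and $r=\lambda^{-1/3}$, and put
\[
\Phi^{\rm in}(y)=\frac Z{|y|}-\sum_{k:\,|x_k|<r}\frac1{|y-x_k|}.
\]
Then, for $|y|\ge8r$,
\[
-|y|^2\,\partial_{|y|}\Phi^{\rm in}(y)\le C\bigl(\lambda+\lambda^{-4/3}h\bigr).
\]
\end{lemma}

\begin{proof}
If $|y|=2r$ and $|x_k|\ge r$, then $v_{r/4}(y-x_k)\le24/|x_k|$. Hence, by \eqref{U} and \eqref{tail},
\[
\Phi^{\rm in}(y)\le\Phi_{1/8}(y)+24\sum_{k:\,|x_k|\ge r}\frac1{|x_k|}
\le C\Bigl(\lambda^{4/3}+\frac h\lambda\Bigr)\qquad(|y|=2r).
\]
Let $\psi$ be normalized and of class $H^1$, and put $P=2C(\lambda+\lambda^{-4/3}h[\psi])$, with the same $C$. The function $u(y)=P/|y|-\Phi^{\rm in}(y)[\psi]$ is harmonic for $|y|>r$, is $O(1/|y|)$ at infinity, and is non-negative for $|y|=2r$. By the maximum principle, it is non-negative for $|y|\ge2r$.

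Write $u(y)=|y|^{-1}\tilde u(\xi)$ with $\xi=y/|y|^2$. The Kelvin transform $\tilde u$ is non-negative and harmonic in $B(0,1/(2r))$. For $|\xi|\le1/(8r)$, the gradient estimate for non-negative harmonic functions gives
\[
|\xi|\,|\nabla\tilde u(\xi)|\le\frac{3|\xi|}{1/(2r)-|\xi|}\,\tilde u(\xi)\le\tilde u(\xi).
\]
Therefore $-|y|^2\partial_{|y|}u=\tilde u+\xi\cdot\nabla\tilde u\ge0$ for $|y|\ge8r$. This says that $-|y|^2\partial_{|y|}\Phi^{\rm in}(y)[\psi]\le P$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\Psi$ be a normalized eigenvector, and put
\[
\tau=E-E_*\ge0,\qquad\lambda=6(1+\tau)^{3/7},\qquad r=\lambda^{-1/3}.
\]
Then $h\Psi=\tau\Psi$ and $\tau\le\lambda^{7/3}$. We have to show that $N\le Z+C\lambda$. If $\lambda>Z$, this follows from Theorem~\ref{thm1}, so assume that $\lambda\le Z$. We count the electrons in three regions.

For $|x|=r$, Proposition~\ref{lower} gives $\Phi_\eps(x)[\Psi]\ge-C\lambda^{4/3}$. By Newton's theorem, the mean of $\Phi_\eps(x)$ over the sphere $|x|=r$ is at most $\{Z-n(B(0,r/2))\}/r$. Hence
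\begin{equation}\label{t1}
\int_{|y|<r/2}\rho\dd y\le Z+C\lambda .
\end{equation}
Five applications of \eqref{shell} give
\begin{equation}\label{t2}
\int_{r/2\le|y|<16r}\rho\dd y\le C\lambda .
\end{equation}
It remains to bound $\nu=\int_{|y|\ge16r}\rho\dd y$.

Choose a smooth non-decreasing function $g$ that vanishes on $[0,8r]$, equals $1$ on $[16r,\infty)$, and satisfies $|g^{(k)}|\le Cr^{-k}$ for $k\le3$. Apply Corollary~\ref{vircor} to $a=ga_R$, with $R\ge16r$. We have $|a'''|\le C/r$ on $[8r,16r]$ and $|a'''|\le C/R$ elsewhere. By \eqref{t2}, the terms containing $a'''$ contribute at most $C\lambda^{4/3}+CN/R$.

On the left of \eqref{virineq} we keep two kinds of pairs: those in which both electrons lie outside $B(0,16r)$, and those in which at least one lies in $B(0,r)$. The other pairs may be dropped, since $K_a\ge0$. If $|x_k|<r$, then $a(r_k)=0$ and
\[
K_a(x_j,x_k)=-a(r_j)\,\partial_{r_j}|x_j-x_k|^{-1}.
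\]
The pairs of the second kind thus combine with the nuclear term to give the radial derivative of $\Phi^{\rm in}$. Let $\chi$ be the characteristic function of $\{|y|\ge16r\}$, and write $\chi_j=\chi(x_j)$. We obtain
\begin{multline*}
\sum_{j<k}\bigl(\chi_j\chi_kK_{a_R}(x_j,x_k)\bigr)[\Psi]\\
\le\int a(|y|)\bigl\{-\partial_{|y|}\Phi^{\rm in}(y)\bigr\}[\Psi_y]\dd y
+C\lambda^{4/3}+\frac{CN}R .
\end{multline*}
On the right, use Lemma~\ref{force} and $0\le a(s)\le g(s)s^2$. Then let $R\to\infty$. By Fatou's lemma, \eqref{K} and the Cauchy--Schwarz inequality, the lower limit of the left-hand side is at least $(\nu^2-\nu)/4$. Since $\int g\rho\le\nu+C\lambda$ by \eqref{t2}, we arrive at
\begin{equation}\label{t3}
\nu^2-\nu\le C\lambda(\nu+\lambda)+C\lambda^{-4/3}\int g(|y|)\,h[\Psi_y]\dd y .
\end{equation}

The last term is removed by the multiplier identity. Apply Lemma~\ref{mult} with $h'=h$ and $w(y)=g(|y|)$. On the support of $w$, \eqref{U} gives $\Phi(y)\le C\lambda^{4/3}+h/2$. Also, $\int\rho\,|\Delta w|\le C\lambda^{5/3}$ by \eqref{t2}. Dropping the term $\int wT\ge0$, we find that
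\begin{align*}
\frac12\int g(|y|)\,h[\Psi_y]\dd y
&\le(\tau+C\lambda^{4/3})\int w\rho\dd y+C\lambda^{5/3}\\
&\le C\lambda^{7/3}(\nu+\lambda).
\end{align*}
Substitution in \eqref{t3} gives $\nu^2-\nu\le C\lambda(\nu+\lambda)$, and hence $\nu\le C\lambda$. Adding this to \eqref{t1} and \eqref{t2}, we obtain $N\le Z+C\lambda$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Let $C$ be the constant in Theorem~\ref{thm2}, and put $C_1=2C$ and $c_1=(2C)^{-7/3}$. If $N>Z+C_1$, an eigenvalue in the stated interval would give
\[
N-Z\le C+\tfrac12(N-Z),
\]
which is false.

Let $N_*$ be the least particle number with $E_{N_*}=E_*$. Then $N_*\ge1$, and the HVZ theorem shows that $E_*$ is an eigenvalue of $H_{N_*}$. Hence $N_*\le Z+C<N$. The sequence $E_N$ is non-increasing, so $E_{N-1}=E_*$ and $\sigma(H_N)=[E_*,\infty)$. The last assertion follows from the absence of singular continuous spectrum.
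\end{proof}

Finally, we explain why the method stops short of the unrestricted conjecture. If all the electrons lie on one sphere, $x_j=s\omega_j$ with $|\omega_j|=1$, then for every choice of $a$
\[
\sum_{j<k}K_a(x_j,x_k)-\sum_j\frac{Za(r_j)}{r_j^2}
=\frac{a(s)}{s^2}\Bigl(\sum_{j<k}\frac1{|\omega_j-\omega_k|}-ZN\Bigr).
\]
The mean of the bracket over independent, uniformly distributed directions is $N(N-1)/2-ZN$, which is negative for $N<2Z+1$. No pointwise estimate of the Coulomb terms in \eqref{virineq} can therefore lower the factor $2$ in Theorem~\ref{thm1}. In Theorem~\ref{thm2}, such shells are controlled by the energy needed to strip the core of its electrons. Whether $H_N$ can have eigenvalues above the interval in Corollary~\ref{cor} when $Z+C_1<N<2Z+2\sqrt Z+1$ remains open.

\begin{thebibliography}{99}

\bibitem{BE} A.~A.~Balinsky and W.~D.~Evans, \emph{On the virial theorem for the relativistic operator of Brown and Ravenhall, and the absence of embedded eigenvalues}, Lett. Math. Phys. \textbf{44} (1998), 233--248.

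\bibitem{DL} F.~J.~Dyson and A.~Lenard, \emph{Stability of matter. I}, J. Math. Phys. \textbf{8} (1967), 423--434.

\bibitem{FS} C.~L.~Fefferman and L.~A.~Seco, \emph{Asymptotic neutrality of large ions}, Comm. Math. Phys. \textbf{128} (1990), 109--130.

\bibitem{LL} E.~Lenzmann and M.~Lewin, \emph{Dynamical ionization bounds for atoms}, Anal. PDE \textbf{6} (2013), 1183--1211.

\bibitem{L} E.~H.~Lieb, \emph{Bound on the maximum negative ionization of atoms and molecules}, Phys. Rev. A \textbf{29} (1984), 3018--3028.

\bibitem{LSST} E.~H.~Lieb, I.~M.~Sigal, B.~Simon and W.~Thirring, \emph{Approximate neutrality of large-$Z$ ions}, Comm. Math. Phys. \textbf{116} (1988), 635--644.

\bibitem{LS} E.~H.~Lieb and B.~Simon, \emph{The Thomas--Fermi theory of atoms, molecules and solids}, Adv. Math. \textbf{23} (1977), 22--116.

\bibitem{N1} P.~T.~Nam, \emph{New bounds on the maximum ionization of atoms}, Comm. Math. Phys. \textbf{312} (2012), 427--445.

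\bibitem{N2} P.~T.~Nam, \emph{The ionization problem in quantum mechanics}, in: The Physics and Mathematics of Elliott Lieb, Vol.~II, EMS Press, 2022.

\bibitem{O} OpenAI, \emph{Uniform excess charge for Coulomb molecules and the outer radius of neutral atoms}, preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{RS} M.~Reed and B.~Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.

\bibitem{SSS} L.~A.~Seco, I.~M.~Sigal and J.~P.~Solovej, \emph{Bound on the ionization energy of large atoms}, Comm. Math. Phys. \textbf{131} (1990), 307--315.

\bibitem{S} J.~P.~Solovej, \emph{The ionization conjecture in Hartree--Fock theory}, Ann. of Math. \textbf{158} (2003), 509--576.

\bibitem{Y} V.~A.~Yudin, \emph{The minimum of potential energy of a system of point charges}, Discrete Math. Appl. \textbf{3} (1993), 75--81.

\end{thebibliography}

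\end{document}
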